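\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{ques}[teo]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\Ww}{\mathcal{W}}
\newcommand{\ph}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\out}{\mathrm{out}}

\title[Topological manifolds up to local moves]{Atlases of topological manifolds up to finitely many local moves}
\author{Claude}
\date{Autonomous unpublished manuscript}

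\begin{document}

\begin{abstract}
We consider closed topological manifolds of a given dimension $n\geq5$, triangulable or not. A finite atlas is encoded by its nerve, a graph whose edges are labelled by the transition maps. We show that there is a finite list of labelled vertex stars, depending only on $n$, such that every finite graph with stars in the list presents a closed $n$-manifold, and every closed $n$-manifold is presented in this way. We prove an analogue of Pachner's theorem: two such graphs present homeomorphic manifolds if and only if they are related by insertions and deletions of single vertices, following finitely many local patterns. Every isotopy class of homeomorphisms is realized by these moves. We also obtain a uniform version of Sullivan's theorem: every topological $n$-manifold has an atlas with $L$-bi-Lipschitz transition maps, where $L$ depends only on $n$.
\end{abstract}

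\maketitle

\section{Introduction}

Our subject is the description of topological manifolds by finite combinatorial data. We fix a dimension $n\geq 5$ and use \cite{KS} as a general reference. A {\it manifold} is a Hausdorff, second countable topological $n$-manifold without boundary, possibly with infinitely many components. It is {\it closed} if it is compact. We write $B_r$ and $D_r$ for the open and closed balls of radius $r$ about $0\in\R^n$.

\smallskip

{\bf The piecewise linear picture.} Closed PL manifolds have a presentation which is local and finite in two senses. First, finitely many vertex links suffice to triangulate all of them in a given dimension. See Cooper and Thurston \cite{CT} for orientable $3$-manifolds and Manin and Weinberger \cite[Section 1.1]{MW} for the general statement; families defined by finitely many local triangulations are studied in \cite{CMP}. Second, by Pachner's theorem \cite{Pa}, combinatorial triangulations of PL homeomorphic closed manifolds are related by bistellar moves, of which there are finitely many types.

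This picture does not apply to topological manifolds. In every dimension $n\geq5$ there are closed manifolds with no PL structure \cite{KS}, and even with no triangulation at all \cite{Ma}. Moreover, homeomorphic PL manifolds need not be PL homeomorphic. Cheeger and Kister \cite{CK} proved that there are only countably many closed manifolds, but their argument gives no bound on local complexity. Friedl, Hirsch and Kegel \cite[Section 1]{FHK} have recently pointed out the lack of a natural presentation of topological manifolds by data which can serve as input for an algorithm. We will show that both halves of the PL picture hold in the topological category, provided that triangulations are replaced by atlases.

\smallskip

{\bf Atlases and their nerves.} A {\it chart} of $M$ is an open embedding $\ph:\R^n\to M$. Its image is denoted by $|\ph|$, and its {\it core} is $\ph(D_1)$. Families of charts are indexed, so repetitions are allowed. A family {\it covers} a set if its cores do, and an {\it atlas} is a family which covers $M$.

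The {\it nerve} of a family is the graph with a vertex for each chart and an edge between $\ph$ and $\psi$ whenever $|\ph|\cap|\psi|\neq\emptyset$. The edge, oriented from $\ph$ to $\psi$, is labelled by the {\it transition map} $\psi^{-1}\ph$, a homeomorphism between open subsets of $\R^n$. The {\it star} of a vertex in a labelled graph is the labelled subgraph spanned by that vertex, which is marked, and its neighbours. A {\it model} is the isomorphism class of a star in the nerve of a finite atlas.

Given a set $\Ss$ of models, an {\it $\Ss$-graph} is a finite labelled graph $G$ all of whose stars belong to $\Ss$. Gluing one copy of $\R^n$ for each vertex according to the labels gives a closed manifold $M(G)$ (Lemma \ref{real}). An {\it $\Ss$-move} is the passage from $G$ to $G-v$, or back, where $v$ is a vertex and both graphs are $\Ss$-graphs. It induces a homeomorphism between $M(G)$ and $M(G-v)$. In a sequence of moves, isomorphisms of labelled graphs are always allowed.

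\smallskip

{\bf The topological results.} These are the main results of the paper.

\begin{teo}\label{models}
For every $n\geq5$ there is a finite set $\Ss_n$ of models such that every closed topological $n$-manifold is homeomorphic to $M(G)$ for some $\Ss_n$-graph $G$.
\end{teo}

\begin{teo}\label{moves}
Let $n\geq 5$. For every finite set $\Ss$ of models, in particular for $\Ss_n$, there is a finite set of models $\Ss^+\supset\Ss$ with the following property. Two $\Ss$-graphs $G,G'$ present homeomorphic manifolds if and only if they are related by a finite sequence of $\Ss^+$-moves. Moreover, every homeomorphism $M(G)\to M(G')$ is isotopic to one induced by such a sequence.
\end{teo}

\begin{teo}\label{lip}
For every $n\geq5$ there is a constant $L=L(n)$ such that every topological $n$-manifold, compact or not, is covered by open embeddings of a Euclidean ball whose transition maps are all $L$-bi-Lipschitz.
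\end{teo}

We add some remarks on these statements and their proofs.
\begin{enumerate}
\item Only finitely many labels occur in $\Ss^+$, so they can be treated as letters. Whether a move at $v$ is allowed depends only on the ball of radius $2$ about $v$, so there are finitely many types of move. In particular, $\Ss_n$-graphs form a decidable set of inputs representing all closed topological $n$-manifolds, and homeomorphism is a recursively enumerable relation on this set.

\item Sullivan's theorem \cite{Su} (see also \cite{TV}) provides locally bi-Lipschitz transition maps, with no bound on the constants. Theorem \ref{lip} bounds them by the dimension alone. At the other extreme, an atlas of sufficiently small distortion forces a closed manifold to be smoothable \cite{Sh}.

\item We first prove existence and connectivity for {\it bounded} atlases, whose transition maps are equicontinuous. Every manifold is a union of $n+1$ smoothable open sets. On one such set at a time, we describe a bounded family by a Riemannian metric, and then extend or deform the metric. To pass from equicontinuity to finiteness we use the Edwards--Kirby theorem, in the manner of \cite{CK}. We also use that a smoothing problem on a ball has finitely many solutions; the corresponding smoothing result for PL manifolds of bounded geometry is in \cite[Appendix A]{MW}. Obtaining bounded geometry by a conformal change is a classical idea \cite{Gr}. Uniformity over all manifolds comes from working on their disjoint union.

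\item The proofs use compactness and do not produce $\Ss_n$, $\Ss^+$ or $L(n)$ explicitly. They give nothing in dimension $4$.
\end{enumerate}

\section{Generalities on families of charts}

We begin by justifying the definitions given above.

\begin{lem}\label{real}
Let $\Ss$ be a set of models and $G$ an $\Ss$-graph.

(1) $M(G)$ is a closed manifold, and the copies of $\R^n$ form an atlas with nerve $G$.

(2) If $G-v$ is also an $\Ss$-graph, the natural map $M(G-v)\to M(G)$ is a homeomorphism.
\end{lem}

\begin{proof}
(1) Suppose that $x$ in the copy $a$ is glued to $y$ in the copy $b$, and $y$ to $z$ in the copy $c$. Then $a,b,c$ lie in the star of $b$, which comes from an actual atlas. So either $a=c$ and $x=z$, or $x$ is glued directly to $z$. Thus the gluings already form an equivalence relation, and each copy embeds as an open set. Two copies are either disjoint or in one star, and in the second case their union is homeomorphic to an open subset of a manifold. Hence $M(G)$ is Hausdorff. In a model, the image of the marked chart is covered by the cores of the charts of the star. So the cores cover $M(G)$, which is therefore compact.

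(2) The map is an open embedding with compact image. The complement of the image is a compact open subset of the copy of $\R^n$ at $v$, so it is empty.
\end{proof}

We say that a chart meets, or lies in, a set when its image does. A family is {\it subordinate} to an open cover if each of its charts lies in a member of the cover. We give the space $\Emb(X,Y)$ of open embeddings the compact-open topology. A subset is {\it precompact} if its closure in $\Emb(X,Y)$ is compact.

\begin{defi}
Let $\Ff,\Gg$ be families of charts of $M$ and $K\subset M$. We write $\Ff\sim_K\Gg$ if for all $R,\ep>0$ there is $\delta>0$ such that
$$\ph(u+B_\delta)\subset\psi(v+B_\ep),\qquad \psi(v+B_\delta)\subset\ph(u+B_\ep)$$
whenever $\ph\in\Ff$, $\psi\in\Gg$, $u,v\in D_R$ and $\ph(u)=\psi(v)\in K$. We write $\sim$ for $\sim_M$. A family $\Ff$ is {\it bounded} if:
\begin{enumerate}
\item[(B1)] its images are locally finite in $M$, and the number of images containing a point is bounded;
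\item[(B2)] $\Ff\sim\Ff$.
\end{enumerate}
\end{defi}

A bounded family is countable. The union of two bounded families $\Ff,\Gg$ is bounded exactly when $\Ff\sim\Gg$. We will often use the following {\it transitivity}: if $\Ff\sim_K\Gg\sim_K\Hh$ and $\Gg$ covers $K$, then $\Ff\sim_K\Hh$.

\begin{lem}\label{basic}
Let $\Ff$ be bounded.

(1) For every $R$, each set $\ph(D_R)$ meets a bounded number of the sets $\psi(D_R)$, where $\ph,\psi\in\Ff$.

(2) $\Ff$ stays bounded if we add, for each $\ph\in\Ff$, a bounded number of charts $\ph\theta$, with all the maps $\theta$ in one precompact subset of $\Emb(\R^n,\R^n)$.
\end{lem}

\begin{proof}
(1) If the two sets meet, then by (B2) the set $\ph^{-1}|\psi|\cap B_{R+1}$ contains a ball of fixed radius. Now compare volumes, using (B1).

(2) Given $R$ and $\ep$, precompactness and invariance of domain give $R'$ and $\delta$ such that, for all $\theta$ and all $u\in D_R$,
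$$\theta(u)\in D_{R'},\qquad \theta(u+B_\delta)\subset\theta(u)+B_\ep,\qquad \theta(u)+B_\delta\subset\theta(u+B_\ep).$$
Hence (B2) is preserved. So is (B1), since $|\ph\theta|\subset|\ph|$.
\end{proof}

{\bf Retouching.} A {\it retouch} of $\Ff$ is a family $\{\ph\theta_\ph\}_{\ph\in\Ff}$, where the embeddings $\theta_\ph$ form a precompact set and $\theta_\ph(D_1)\supset D_1$. Images can only shrink and cores can only grow. A retouch of a retouch is a retouch, and the union of a bounded family with a retouch of it is bounded.

Fix a diffeomorphism $\sigma:\R^n\to B_2$ which is the identity on $D_1$. The {\it trimming} of $\Ff$ is the retouch $\Ff^\flat=\{\ph\sigma\}$. If $\Ff$ is bounded, the nerve of $\Ff^\flat$ has bounded degree by Lemma \ref{basic}. A family whose nerve has bounded degree can be {\it coloured}, that is, divided into finitely many subfamilies each having pairwise disjoint images.

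\begin{defi}
A family has {\it finite type} if it satisfies (B1) and its nerve has bounded degree and finitely many distinct labels.
\end{defi}

Such a family is bounded: for each of its transition maps $\tau$, the set of $u\in D_R$ with $\tau(u)\in D_R$ is a compact subset of the domain of $\tau$, so (B2) follows from uniform continuity. If $\Ff$ has finite type, so does $\Ff\cup\Ff^\flat$.

\section{Reduction to finite type}

We recall the two deep results that we need. The first is the deformation theorem of Edwards and Kirby \cite[Theorem 5.1]{EK}, in the following form.

\begin{teo}\label{EK}
Let $X$ be a manifold, $O$ an open neighbourhood of a compact set $K$, and $V$ an open neighbourhood of a closed set $C$. On a neighbourhood of the inclusion in $\Emb(O,X)$ there is a continuous map $e\mapsto\hat e$ to the group of homeomorphisms of $X$ supported in a fixed compact set, such that: the inclusion goes to the identity; $\hat e=e$ on $K$; and $\hat e$ is the identity on $C$ whenever $e$ is the identity on $O\cap V$.
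\end{teo}

(If $e_t$ is the deformation given in \cite{EK}, from $e_0=e$ to an embedding $e_1$ which is the identity on $K$, then $\hat e$ is $e_0e_1^{-1}$ extended by the identity.)

Let CAT be one of TOP, LIP, DIFF, where LIP refers to locally bi-Lipschitz homeomorphisms.

\begin{teo}\label{KS}
Let $K\subset V\subset\R^n$, with $K$ compact and $V$ open. The {\rm CAT} structures on $\R^n$ having a given restriction to $V$ fall into finitely many classes with the following property. For $\Sigma,\Sigma'$ in one class and every $\ep>0$, there is a {\rm CAT} isomorphism $(\R^n,\Sigma)\to(\R^n,\Sigma')$ which is the identity on $K$ and moves every point by less than $\ep$. If $K=V=\emptyset$ there is a single class.
\end{teo}

For TOP there is nothing to prove. For DIFF, choose a compact polyhedron $P$ with $K\subset P\subset V$. By \cite[Essay IV, Theorem 10.1]{KS}, the concordance classes rel $P$ of the structures in question inject into $[(\R^n,P),(\mathrm{TOP}/\mathrm{O},*)]$. This set is finite, because the homotopy groups of $\mathrm{TOP}/\mathrm{O}$ are finite (\cite[Essay V]{KS}, \cite{KM}), and it is a point if $P=\emptyset$. Concordance rel $P$ implies $\ep$-isotopy rel $P$ by \cite[Essay I, Theorem 4.1]{KS}. For LIP there is always a single class, by the relative form of Sullivan's approximation theorem (\cite{Su}, \cite[Section 4]{TV}). The LIP case is used only for Theorem \ref{lip}.

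\begin{lem}\label{net}
Let $X,Y$ be manifolds, $K\subset X$ compact, and $V$ an open neighbourhood of a closed set $C\subset X$. Let $E\subset\Emb(X,Y)$ be a precompact set whose members all coincide on $V$. Then there is a precompact set of homeomorphisms $\gamma_e$ of $X$, $e\in E$, equal to the identity on $C$ and outside a fixed compact set, such that only finitely many distinct maps occur among the $e\gamma_e|_K$. The $\gamma_e$ can be taken uniformly as close to the identity as we wish.
\end{lem}

\begin{proof}
Let $O$ be a relatively compact open neighbourhood of $K$, and let $e_0\in\overline E$. For $e\in\overline E$ near $e_0$, the embedding $e^{-1}e_0|_O$ is defined, depends continuously on $e$, and is the identity on $O\cap V$. For $e$ in a small compact neighbourhood of $e_0$ in $\overline E$, Theorem \ref{EK} gives a small homeomorphism $\gamma_e$, continuous in $e$, with $e\gamma_e=e_0$ on $K$. Cover $\overline E$ by finitely many such neighbourhoods.
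\end{proof}

\begin{prop}\label{finite}
Let $\Ff$ be a bounded family of topological charts of a {\rm CAT} manifold. Let $\Cc\subset\Ff$ be a subfamily of finite type, possibly empty, made of {\rm CAT} charts. Then $\Ff$ has a retouch of finite type made of {\rm CAT} charts, in which the charts of $\Cc$ are unchanged on $D_1$.
\end{prop}

\begin{proof}
Trim $\Ff$ and colour the charts not in $\Cc$. Adding one colour at a time to $\Cc$, we reduce to the case $\Ff=\Cc\cup\Dd$, where the nerve has bounded degree and $\Dd$ has pairwise disjoint images. We will repeatedly divide $\Dd$ into finitely many classes and treat each class separately.

\smallskip

{\it Step 1: a common source.} For $\ph\in\Dd$, let $\psi_1,\dots,\psi_k$ be the charts of $\Cc$ which meet $|\ph|$, and put $X=\bigcup|\psi_i|$. The CAT manifold $X$ with its charts $\psi_i$ is determined by their transition maps, so there are finitely many possibilities for it. By (B2) there is $\delta<1$, independent of $\ph$, such that
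$$v\in D_2,\quad \psi_i(v)\in\ph(D_3)\quad\Longrightarrow\quad\psi_i(v+B_{5\delta})\subset\ph(B_4).$$
Fix a finite $\delta$-dense set $P\subset D_2$. Let $I$ be the set of pairs $(i,p)$, $p\in P$, such that $\psi_i((p+D_\delta)\cap D_2)$ meets $\ph(D_3)$. Let $K_0$, $K_1$, $O$ be the unions over $I$ of the sets $\psi_i(p+D_\delta)$, $\psi_i(p+D_{2\delta})$, $\psi_i(p+B_{3\delta})$ respectively. Then
\begin{equation}\label{overlap}
\ph(D_3)\cap\bigcup\psi_i(D_2)\subset K_0\subset\operatorname{Int}K_1\subset K_1\subset O\subset\ph(B_4).
\end{equation}
We divide $\Dd$ so that $(X,\psi_1,\dots,\psi_k)$ and $I$ can be identified throughout each class. Then $K_0,K_1,O$ are identified too.

\smallskip

{\it Step 2: a common embedding.} The maps $e_\ph=\ph^{-1}|_O:O\to B_4$ are equicontinuous by (B2). Any limit of them is injective. Indeed, if it identifies $x=\psi_i(v)$ with $y$, then (B2) gives $y\in\psi_i(v+B_\ep)$ for every $\ep$. By the Arzel\`a--Ascoli theorem they form a precompact subset of $\Emb(O,\R^n)$.

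By Lemma \ref{net}, after a further division, there are homeomorphisms $\gamma_\ph$ of $O$ such that all the maps $e_\ph\gamma_\ph$ restrict to one embedding $e$ of $K_1$. Let $\Gamma_\ph$ be $e_\ph\gamma_\ph e_\ph^{-1}$, extended by the identity to $\R^n$. These homeomorphisms form a precompact set, and we may assume that they move points by less than $1/12$. The chart $\ph_1=\ph\Gamma_\ph^{-1}$ satisfies $\ph_1^{-1}=e$ on $K_1$.

\smallskip

{\it Step 3: a common structure.} Let $\Sigma_\ph$ be the CAT structure on $\R^n$ pulled back by $\ph_1$. On $e(\operatorname{Int}K_1)$ it is the image under $e$ of the structure of $X$, so it does not depend on $\ph$ there. By Theorem \ref{KS}, after a last division, there are CAT isomorphisms $\alpha_\ph:(\R^n,\Sigma_\ph)\to(\R^n,\Sigma)$, equal to the identity on $e(K_0)$, with $\Sigma$ independent of $\ph$. Enumerate the class, and require the $j$-th of these maps to move points by less than $1/(12j)$. Then they form a precompact set. Choose also one CAT isomorphism $\beta$ from $(\R^n,\Sigma)$ to the standard $\R^n$ which moves points by less than $1/12$.

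Now $\ph_2=\ph_1\alpha_\ph^{-1}\beta^{-1}$ is a CAT chart, and $\ph_2^{-1}=\beta e$ on $K_0$. The maps $\ph^{-1}\ph_2$ form a precompact set and move points by less than $1/4$. Hence
$$\ph(D_1)\subset\ph_2(D_{3/2})\subset\ph_2(B_2)\subset\ph(D_3).$$
By \eqref{overlap}, $\ph_2(B_2)\cap\psi_i(B_2)\subset K_0$. So the transition from $\psi_i|_{B_2}$ to $\ph_2|_{B_2}$, including its domain, is determined by $\beta e$. Fix a diffeomorphism $\theta:\R^n\to B_2$ with $\theta(D_1)=D_{3/2}$. The family $\Cc^\flat\cup\{\ph_2\theta\}_{\ph\in\Dd}$ is the required retouch.
\end{proof}

Retouching changes the transition maps. The next proposition compares two atlases without changing the transitions within either one, except by trimming.

\begin{prop}\label{match}
Let $\Aa,\Bb$ be atlases of finite type on $M$ with $\Aa\sim\Bb$. There is a homeomorphism $H$ of $M$, isotopic to the identity, such that $\Aa^\flat\cup H\Bb^\flat$ has finite type.
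\end{prop}

\begin{proof}
Colour $\Bb$ by $1,\dots,N$ and fix radii $3=r_0>r_1>\dots>r_N>2$. By induction on $c$, we replace $\Bb$ by its image under a homeomorphism so that $\Aa\sim\Bb$ still holds and only finitely many transition maps occur from the restrictions $\psi'|_{B_{r_c}}$, with $\psi'\in\Bb$ of colour at most $c$, to the charts of $\Aa$. There is nothing to do for $c=0$.

Let $\psi$ have colour $c+1$, and let $Y$ be the union of the images of the charts of $\Aa$ which meet $\psi(D_4)$. The number of these charts is bounded: boundedly many cores meet $\psi(D_4)$, they cover it, and the nerve of $\Aa$ has bounded degree. So there are finitely many possibilities for $Y$ with its charts. The embeddings $\psi|_{B_4}:B_4\to Y$ take values in the compact union of the cores. For each $Y$ they form a precompact set by (B2), as in Step 2 above.

Let $V$ and $C$ be the preimages in $B_4$ of $\bigcup\psi'(B_{r_c})$ and $\bigcup\psi'(D_{r_{c+1}})$, where $\psi'$ has colour at most $c$. Since $\Bb$ has finite type, there are finitely many possibilities for $(V,C)$. There are also finitely many for $\psi|_V:V\to Y$. Indeed, in a chart $\ph$ of $Y$ this map is the union of the compositions $(\ph^{-1}\psi'|_{B_{r_c}})(\psi'^{-1}\psi)$, and the inductive hypothesis applies.

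Apply Lemma \ref{net}, with $K=D_3$, to each of the resulting finitely many classes, obtaining homeomorphisms $\gamma_\psi$ of $B_4$. Let $H'$ be $\psi\gamma_\psi\psi^{-1}$ on each $\psi(B_4)$ of colour $c+1$, and the identity elsewhere. It is isotopic to the identity by the Alexander trick. It does not change the maps $\psi'|_{B_{r_{c+1}}}$ of lower colour. The maps $H'\psi|_{D_3}$ have finitely many transitions to $\Aa$.

It remains to check that $H'\Bb\sim\Bb$, which gives $\Aa\sim H'\Bb$ by transitivity. Let $\Gg$ consist of the charts $u\mapsto\psi(5u)$, with $\psi$ of colour $c+1$, and let $Z$ be the union of their cores. Then $H'\Gg$ is a retouch of $\Gg$ covering $Z$, and $H'\Bb\sim H'\Gg\sim\Bb$. Hence $H'\Bb\sim_Z\Bb$. If $\psi''\in\Bb$, $v\in D_R$ and $\psi''(v)\notin Z$, then by (B2) the set $\psi''(v+B_\delta)$ misses the support of $H'$, for a $\delta$ depending only on $R$. So the relation holds outside $Z$ as well.

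After the last colour, $\Aa^\flat\cup\Bb^\flat$ has finitely many labels, and it has bounded degree by Lemma \ref{basic}.
\end{proof}

\section{Riemannian metrics carried by a bounded family}

A {\it patch} on $M$ is a pair $(U,f)$, where $U\subset M$ is an open set with a smooth structure and $f:M\to[0,1]$ is continuous with support in $U$. An open cover of $M$ is {\it $\eta$-fine} for the patch if $f$ oscillates by less than $\eta$ on each of its members. In this section we fix a patch and a $1/100$-fine cover $\Ww$.

A {\it metric} is a continuous Riemannian metric on $U$. Two metrics are {\it $\Lambda$-comparable} on a set if the ratio of their norms lies in $[1/\Lambda,\Lambda]$ there, and {\it comparable} if this holds for some $\Lambda$. Let $g_E$ be the Euclidean metric. If $\psi:B_r\to U$ is a smooth embedding and $\psi^*g$ is $\Lambda$-comparable with $g_E$, then
\begin{equation}\label{balls}
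B_g(\psi(0),r/\Lambda)\subset\psi(B_r)\subset B_g(\psi(0),\Lambda r),
\end{equation}
where $B_g$ denotes a ball for the path distance $d_g$. The first inclusion holds because a path from $\psi(0)$ which leaves $\psi(B_r)$ must first cross the image of every sphere of radius less than $r$.

A family of smooth charts of $U$ {\it fits} $g$ if, for every $R$, the metrics $\ph^*g$ are comparable with $g_E$ on $D_R$, with a constant independent of $\ph$. By \eqref{balls}, {\it two families which fit the same metric are related by $\sim$}.

\smallskip

{\bf Scales.} Fix $\Lambda\geq2$. A radius $r\in(0,1]$ is {\it admissible} for $g$ at $x$ if there is a smooth embedding $\psi:B_r\to U$ such that $\psi(0)=x$, the image lies in a member of $\Ww$, and $\psi^*g$ is $\Lambda$-comparable with $g_E$. Let $r_g(x)$ be the supremum of the admissible radii. It is positive by continuity of $g$. If $\Lambda d_g(x,y)<s<r$, then $y\in\psi(B_s)$ by \eqref{balls}, so $r-s$ is admissible at $y$. Thus $r_g$ is $\Lambda$-Lipschitz. A {\it scale} for $g$ is a $\Lambda$-Lipschitz function $\rho$ on $(U,d_g)$ with $0<\rho\leq r_g$.

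\begin{lem}\label{whitney}
Let $\rho$ be a scale for $g$, put $h=\rho^{-2}g$, and let $Z=\{f\geq t\}$ with $t\geq0.3$. There is a bounded family $\Ee$ of smooth charts $\ph$, with $\ph(0)\in Z$, which covers $Z$, is subordinate to $\Ww$, fits $h$, and has images of $g$-diameter at most $1$. The bound in {\rm (B1)} and the constants of the fit depend only on $n$ and $\Lambda$ (and $R$).
\end{lem}

We call $\Ee$ a {\it Whitney family} for $(g,\rho)$ over $Z$.

\begin{proof}
For $x\in U$, put $s=\rho(x)/(2\Lambda^2)$, take an admissible embedding $\psi$ of $B_s$ at $x$, and define $\xi_x(u)=\psi(su)$ on $B_1$. On its image, $|\rho-\rho(x)|\leq\Lambda^2s=\rho(x)/2$. So the ratio of the norm of $\xi_x^*h$ to the Euclidean norm lies in $[1/A,1]$, where $A=3\Lambda^3$. Put
$$a=\frac1{2A},\qquad b=\frac a{2A},\qquad \ph_x(u)=\xi_x\Bigl(\frac{au}{\sqrt{1+|u|^2}}\Bigr).$$
These charts fit $h$. The image of $\ph_x$ lies in $B_h(x,a)$, and its core contains $B_h(x,b)$. Since $g\leq h$, the image has $g$-diameter at most $1$.

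Let $\Ee$ consist of the $\ph_x$ with $x$ in a maximal $b$-separated subset of $(Z,d_h)$. It covers $Z$. If $\ph_x\in\Ee$ meets $B_h(y,a)$, then $x\in B_h(y,1/A)\subset\xi_y(B_1)$. The corresponding points $\xi_y^{-1}(x)$ are $b$-separated in $B_1$, so their number is bounded. All the charts lie in $\{f\geq0.2\}$, which is closed in $M$ and contained in $U$. This proves (B1), and (B2) follows from the fit.
\end{proof}

\begin{lem}\label{metric}
Let $\Ff$ be a bounded family subordinate to $\Ww$, and let $\Cc\subset\Ff$ be a family of finite type, possibly empty, of smooth charts of $U$. There are a retouch $\Ff^*$ of $\Ff$ and a metric $g$ such that:

(1) the charts of $\Cc$ are unchanged on $D_1$;

(2) the charts of $\Ff^*$ which come from $\Cc$ or meet $\{f\geq0.1\}$ are smooth and fit $g$;

(3) for all large $\Lambda$, $r_g=1$ on the images of the charts in {\rm (2)}.
\end{lem}

\begin{proof}
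The charts of $\Ff$ which belong to $\Cc$ or meet $\{f\geq0.1\}$ lie in $U$. By Proposition \ref{finite} they have a smooth retouch $\Gg$ of finite type. Let $\chi\geq0$ be a continuous function on $\R^n$, equal to $1$ on $D_3$ and supported in $D_4$. Let $\chi_0\geq0$ be a continuous function on $U$ vanishing exactly on the closed set $\bigcup_{\ph\in\Gg}\ph(D_3)$. For any metric $g^0$, put
$$g=\chi_0\,g^0+\sum_{\ph\in\Gg}\ph_*(\chi g_E).$$
As $\Gg$ has finite type, only finitely many metrics $\ph^*g|_{D_3}$ occur. So they are all $\Lambda$-comparable with $g_E$ for large $\Lambda$, and the radius $1$ is admissible at every point of $\ph(B_2)$. Let $\Ff^*$ consist of $\Gg^\flat$ and the remaining charts of $\Ff$.
\end{proof}

\section{The existence results}

Every open cover of an $n$-manifold has an open refinement which is a union of $n+1$ families of pairwise disjoint sets \cite{Os}. Apply this to a cover by charts. We obtain patches $(U_j,f_j)$, $1\leq j\leq m=n+1$, with $\max_jf_j=1$. We put
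\begin{equation}\label{patches}
F_0=0,\qquad F_j=\max(f_1,\dots,f_j),\qquad \eta=\frac1{100m},
\end{equation}
and choose a cover $\Ww$ which is $\eta$-fine for all these patches.

\begin{prop}\label{exist}
Every manifold has a bounded atlas.
\end{prop}

\begin{proof}
We construct by induction a bounded family subordinate to $\Ww$ which covers $\{F_j=1\}$. For $j=0$ take the empty family. Given the family $\Ff$ for $j$, apply Lemma \ref{metric} on the patch $(U_{j+1},f_{j+1})$, obtaining $\Ff^*$ and $g$. Take $\Lambda$ large, and let $\Ee$ be a Whitney family for $(g,r_g)$ over $\{f_{j+1}=1\}$.

A chart of $\Ff^*$ which meets an image of $\Ee$ meets $\{f_{j+1}\geq0.1\}$. Such charts fit $g$, and $r_g=1$ on their images. So they fit $r_g^{-2}g$, as $\Ee$ does. Hence $\Ff^*\cup\Ee$ is bounded, and it covers $\{F_{j+1}=1\}$.
\end{proof}

\subsection{Proof of Theorem \ref{models}}
By \cite{CK} there are countably many homeomorphism types of closed connected manifolds. Let $M$ be the disjoint union of one manifold of each type. By Propositions \ref{exist} and \ref{finite}, $M$ has an atlas of finite type. It is finite on each component by (B1), and only finitely many stars occur in its nerve. Let $\Ss_n$ be the set of these stars. \qed

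\subsection{Proof of Theorem \ref{lip}}
Every manifold $M$ has a LIP structure \cite{Su,TV}. By Propositions \ref{exist} and \ref{finite}, it has an atlas of finite type made of LIP charts. Restrict these charts to $B_2$. There are finitely many transition maps, and each is the restriction of a locally bi-Lipschitz homeomorphism to a relatively compact subset of its domain. So they are all $L$-bi-Lipschitz for some $L$ depending on $M$.

If no constant worked for all manifolds, there would be manifolds $M_k$ for which the constant $k$ fails, for $k=1,2,\dots$. Then no constant would work for their disjoint union, a contradiction. \qed

\section{The connectivity results}

In this section all the components $M_i$ of $M$ are compact.

\begin{defi}
Two bounded atlases $\Aa,\Aa'$ of $M$ are {\it linked} if for every $i$ there is a finite sequence of atlases
$$\Aa|_{M_i}=\Aa_{i,0},\ \Aa_{i,1},\ \dots,\ \Aa_{i,N_i}=\Aa'|_{M_i}$$
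such that all the unions $\Aa_{i,k}\cup\Aa_{i,k+1}$, placed on disjoint copies of the $M_i$, form one bounded atlas.
\end{defi}

The lengths $N_i$ need not be bounded. Being linked is an equivalence relation, and bounded atlases with $\Aa\sim\Aa'$ are linked. In particular, a bounded atlas is linked to its retouches.

\begin{prop}\label{linked}
Any two bounded atlases of $M$ are linked.
\end{prop}

The proof rests on two claims.

\medskip

{\bf Claim 1.} {\it Let $(U,f)$ be a patch, $\Ww$ a $1/100$-fine cover, and $\Aa$ a bounded atlas subordinate to $\Ww$. Suppose that the charts of $\Aa$ which meet $\{f\geq0.1\}$ are smooth and fit a metric $g$. Let $\hat g$ be a metric equal to $g$ where $f\leq0.5$. Then, for all large $\Lambda$, $\Aa$ is linked to $\Aa^{\out}\cup\Ee$, where $\Aa^{\out}$ consists of the charts of $\Aa$ which meet $\{f\leq0.3\}$, and $\Ee$ is a Whitney family for $(\hat g,r_{\hat g})$ over $\{f\geq0.3\}$.}

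\medskip

{\bf Claim 2.} {\it For every open cover $\Vv$ of $M$, every bounded atlas is linked to one subordinate to $\Vv$.}

\subsection{Proof of Proposition \ref{linked}}
We deduce the proposition from the claims and postpone their proofs. Take patches, a cover $\Ww$ and notation as in \eqref{patches}. By Claim 2 we may assume that the given atlases $\Aa,\Aa'$ are subordinate to $\Ww$. Put
$$t_j=0.7+3j\eta,\qquad K_j=\{F_j\geq t_j\},$$
so that $K_0=\emptyset$ and $K_m=M$. It suffices to show, by induction on $j$, that $\Aa$ is linked to an atlas $\Aa_j$ subordinate to $\Ww$ with $\Aa_j\sim_{K_j}\Aa'$. Take $\Aa_0=\Aa$. Given $\Aa_j$, we work on the patch $(U,f)=(U_{j+1},f_{j+1})$.

The charts of $\Aa'$ which lie in $K_j$ and meet $\{f\geq0.1\}$ cover
$$Q_1=\{F_j\geq t_j+\eta\}\cap\{f\geq0.1\}.$$
By Proposition \ref{finite} they have a smooth retouch $\Cc$ of finite type. Both $\Aa_j\cup\Cc$ and $\Aa'\cup\Cc$ are bounded, the first by the inductive hypothesis. Apply Lemma \ref{metric} to each of them, with this same $\Cc$. We obtain atlases $\Bb\sim\Aa_j$ and $\Bb'\sim\Aa'$, with metrics $g$ and $g'$. By transitivity, $\Bb\sim_{K_j}\Bb'$. In the charts of $\Cc$, both metrics are uniformly comparable with $g_E$ on $D_1$. So $g$ and $g'$ are comparable on $Q_1$.

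Put $\hat g=(1-\chi)g+\chi g'$, where $\chi:U\to[0,1]$ is continuous, vanishes where $f\leq0.5$, and equals $1$ where $f\geq0.6$. Then $\hat g$ is comparable with $g'$ on
$$Q=Q_1\cup\{f\geq0.6\}.$$
So the family $\Bb'_Q$ of charts of $\Bb'$ lying in $Q$ fits $\hat g$. Take $\Lambda$ so large that $r_{\hat g}=1$ on the cores of $\Bb'_Q$ and that Claim 1 applies to $\Bb$. Then $\Aa_j$ is linked to $\Aa_{j+1}=\Bb^{\out}\cup\Ee$. We compare the two parts of this atlas with $\Bb'$ over $K_{j+1}$.

A point of $K_{j+1}$ in a chart of $\Bb^{\out}$ has $f<0.4$, hence $F_j\geq t_{j+1}$. So it lies in $K_j$, and therefore $\Bb^{\out}\sim_{K_{j+1}}\Bb'$.

Now let $\ph\in\Ee$ meet $K_{j+1}$, and let $\psi\in\Bb'$ meet $|\ph|$. On $|\psi|$ we have $f>0.3-2\eta$. Moreover, either $F_j>t_{j+1}-2\eta=t_j+\eta$ on $|\psi|$, or $f>t_{j+1}-2\eta>0.6$ on $|\psi|$. Hence $\psi\in\Bb'_Q$. Since the cores of these $\psi$ cover $|\ph|$, we have $r_{\hat g}=1$ on $|\ph|$. Thus all these charts $\ph$ and $\psi$ fit $\hat g$, and $\Ee\sim_{K_{j+1}}\Bb'$.

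So $\Aa_{j+1}\sim_{K_{j+1}}\Bb'\sim\Aa'$, which completes the induction.

\medskip

{\it Proof of Claim 1.} Put $Z=\{f\geq0.2\}$, $Y=\{f\geq0.5\}$ and $T=\{0.2\leq f\leq0.4\}$. The set $Z$ is covered by charts which fit $g$. Take $\Lambda$ so large that the radius $1$ is admissible for $g$ at every point of $Z$.

For $t\in[0,1]$, let $g_t=(1-t)g+t\hat g$ and $r_t=r_{g_t}$. These metrics agree outside $Y$, so the $g_t$-distance $\ell(x)\in[0,\infty]$ from $x$ to $Y$ does not depend on $t$. For $\kappa\in(0,1]$, define a scale for $g_t$ and the corresponding metric by
$$\rho_{t,\kappa}=\min\bigl(r_t,\max(\kappa,\Lambda\ell)\bigr),\qquad h_{t,\kappa}=\rho_{t,\kappa}^{-2}\,g_t.$$
Note that $\rho_{t,1}=r_t$, and that $h_{0,1}=g$ on $Z$.

At a point of $T$, an admissible embedding of $B_1$ for $g$ misses $Y$, because $\Ww$ is fine. So $r_t=1$ there, and $\ell\geq1/\Lambda$ by \eqref{balls}. Hence
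\begin{equation}\label{collar}
h_{t,\kappa}=g\quad\text{on }T,\text{ for all }t,\kappa.
\end{equation}
At any point of $Z$, the restriction of such an embedding to the radius $\min(1,\ell/\Lambda)$ misses $Y$. So $r_t\geq\min(1,\ell/\Lambda)$ on $Z$. By continuity of $g_t$ and compactness of $(Z\cap M_i)\times[0,1]$, there is a power $\kappa_i$ of $1/2$ such that $r_t\geq\kappa_i$ on $Z\cap M_i$ for all $t$. Put $\mu=\min(1,\max(\kappa_i,\Lambda\ell))$, which does not depend on $t$. The two lower bounds for $r_t$ give
\begin{equation}\label{steady}
\Lambda^{-2}\mu\leq\rho_{t,\kappa_i}\leq\mu\quad\text{on }Z\cap M_i,\text{ for all }t.
\end{equation}

On $M_i$ we move the pair $(t,\kappa)$ from $(0,1)$ to $(1,1)$ in three stages. First halve $\kappa$ repeatedly until it reaches $\kappa_i$. Then increase $t$ from $0$ to $1$, in steps so small that consecutive metrics $g_t$ are $2$-comparable on $Z\cap M_i$. Finally double $\kappa$ repeatedly until it reaches $1$. Halving or doubling $\kappa$ changes the scale by a factor at most $2$. Together with \eqref{steady}, this shows that consecutive metrics $h_{t,\kappa}$ are always $2\Lambda^2$-comparable on $Z\cap M_i$.

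For the $k$-th pair, take a Whitney family $\Ee_{i,k}$ for $(g_t,\rho_{t,\kappa})$ over $M_i\cap\{f\geq0.3\}$. Consider the sequence formed by $\Aa|_{M_i}$ followed by the atlases $\Aa^{\out}|_{M_i}\cup\Ee_{i,k}$. All the Whitney charts lie in $Z$, so consecutive Whitney families fit a common metric. The first one fits $g$, and so do the charts of $\Aa$ which meet its images. A chart of $\Aa^{\out}$ which meets a Whitney chart lies in $T$, so it fits every $h_{t,\kappa}$ by \eqref{collar}. All the constants involved are independent of $i$ and $k$. Hence the unions of consecutive atlases form one bounded atlas. \qed

\medskip

{\it Proof of Claim 2.} Trim the given atlas $\Aa$ and colour it by $1,\dots,N$. In this proof, let $U_j$ be the union of the images of colour $j$, with the smooth structure given by those charts. Fix a continuous function $\R^n\to[0,1]$, equal to $1$ on $D_1$ and supported in $D_2$. Transport it by each chart of colour $j$ to obtain $f_j$. Then the $(U_j,f_j)$ are patches and $\max f_j=1$.

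By (B2) there is $\delta>0$ such that every $f_j$ oscillates by less than $1/100$ on every set $\ph(p+B_\delta)$, with $\ph\in\Aa$ and $p\in D_1$. Let $\Aa_0$ consist of the charts $u\mapsto\ph(p+\frac\delta2\sigma(u))$, with $p$ in a finite $\frac\delta2$-dense subset of $D_1$. This is an atlas, linked to $\Aa$ by Lemma \ref{basic}.

We construct linked atlases $\Aa_1,\dots,\Aa_N$ such that every chart of $\Aa_j$ lies in an image of $\Aa_{j-1}$, and every chart of $\Aa_j$ which meets $\{f_j=1\}$ lies in a member of $\Vv$. Given $\Aa_{j-1}$, use its images as the cover $\Ww$; this cover is $1/100$-fine. Lemma \ref{metric}, on the patch $(U_j,f_j)$, gives a retouch and a metric $g$. Put $\hat g=\lambda g$, where $\lambda\geq1$ is continuous, equals $1$ where $f_j\leq0.5$, and equals a constant $\lambda_i$ on $M_i\cap\{f_j\geq0.9\}$. Since $M_i\cap\{f_j=1\}$ is compact, we can choose $\lambda_i$ so large that every set of $\hat g$-diameter at most $1$ which meets it lies in a member of $\Vv$. Claim 1 then gives $\Aa_j$.

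A chart of $\Aa_N$ meets some set $\{f_j=1\}$. It lies in the image of a chart of $\Aa_j$ which also meets that set, and hence in a member of $\Vv$. This proves Claim 2 and completes the proof of Proposition \ref{linked}. \qed

\subsection{Proof of Theorem \ref{moves}}
Moves preserve the manifold by Lemma \ref{real}. For the converse we may treat one component at a time. There are countably many connected $\Ss$-graphs. There are also countably many isotopy classes of homeomorphisms between two closed manifolds, because the homeomorphism group of a closed manifold is separable and locally contractible \cite{EK}. So we can list triples $(G_i,G_i',\Phi_i)$ representing all pairs of connected $\Ss$-graphs together with an isotopy class of homeomorphisms $\Phi_i:M(G_i)\to M(G_i')$.

Let $M$ be the disjoint union of the manifolds $M_i=M(G_i)$. It has an atlas $\Aa$ given by the $G_i$, and an atlas $\Aa'$ pulled back from the $G_i'$ by the $\Phi_i$. Both have finite type, so they are bounded. By Proposition \ref{linked} they are linked by sequences $\Aa_{i,k}$. Apply Proposition \ref{finite}, with CAT${}={}$TOP, to the disjoint union of the intermediate atlases. We may then assume that the disjoint union of all the $\Aa_{i,k}$ has finite type. The unions of consecutive atlases remain bounded by Lemma \ref{basic}.

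Now take one copy of $M_i$ for each pair $(i,k)$ with $0\leq k<N_i$, carrying the two atlases $\Aa_{i,k}$ and $\Aa_{i,k+1}$. Proposition \ref{match}, applied to the disjoint union of these copies, gives homeomorphisms $H_{i,k}$ of $M_i$, isotopic to the identity, such that the families $\Aa_{i,k}^\flat\cup H_{i,k}\Aa_{i,k+1}^\flat$ together have finite type. Put
$$\Bb_{i,k}=H_{i,0}\cdots H_{i,k-1}\,\Aa_{i,k}^\flat,\qquad H_i=H_{i,0}\cdots H_{i,N_i-1},$$
and consider the sequences of atlases
$$\Aa_{i,0},\ \Bb_{i,0},\ \Bb_{i,1},\ \dots,\ \Bb_{i,N_i},\ H_i\Aa_{i,N_i}.$$
A homeomorphism of $M_i$ does not change the nerve of a family. So the unions of consecutive terms have nerves of uniformly bounded degree, with finitely many labels altogether.

Pass from each term to the next by inserting the new charts one at a time and then deleting the old ones one at a time. Every intermediate family is a finite atlas contained in one of these unions. Hence only finitely many models occur; let $\Ss^+$ consist of these and of $\Ss$. We have obtained a sequence of $\Ss^+$-moves from $G_i$ to $G_i'$. It induces the homeomorphism $\Phi_iH_i^{-1}$, which is isotopic to $\Phi_i$. \qed

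\medskip

Two natural questions remain open.

\begin{ques}
Is there a finite set $\Ss$ of models which presents all closed $n$-manifolds and for which one can take $\Ss^+=\Ss$?
\end{ques}

\begin{ques}
Do finitely many models suffice to present all closed topological $4$-manifolds?
\end{ques}

\end{document}
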